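# Sharp entropic repulsion for the uniformly convex ∇φ interface model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the ∇φ interface model on $\mathbb Z^d$, $d\ge2$, with an arbitrary even, uniformly convex potential, conditioned to stay above a hard wall. We determine the exact leading order of the cost of the conditioning, the pointwise height of the conditioned interface, and its local limit. For non-Gaussian potentials only orders of magnitude were known. In $d=2$ the leading cost does not depend on the potential. In $d\ge3$ it involves both the homogenized stiffness and a nonlinear capacity of a single site, and the cost divided by $N^{d-2}\log N$ need not converge.

## 1. Introduction

### 1.1 The problem

Let $d\ge2$, and let $V\in C^2(\mathbb R)$ be even, with $V(0)=0$ and $0<c_-\le V''\le c_+$. Put
$$\nabla_i\phi(x)=\phi(x+e_i)-\phi(x),\qquad H(\phi)=\sum_{x,i}V(\nabla_i\phi(x)).$$
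For finite $U\subset\mathbb Z^d$, let $\mu_U$ be the probability measure with density proportional to $e^{-H}$ on functions vanishing off $U$. Write $B(x,L)$ for the sup-norm ball and $B_L=B(0,L)$. As $L\to\infty$, the law of $\nabla\phi$ under $\mu_{B_L}$ converges to the zero-tilt gradient Gibbs state. If $d\ge3$, then $\mu_{B_L}$ itself converges to a Gibbs measure $\mu$ [FS, Fu].

For $K\subset\mathbb R^d$ put $K_N=NK\cap\mathbb Z^d$. We treat two settings.

* **(A)** $d\ge2$, $\Lambda$ is a bounded connected Lipschitz domain, and $P_N=\mu_{\Lambda_N}$.
* **(B)** $d\ge3$, $\Lambda=\mathbb R^d$, and $P_N=\mu$.

Let $D\subset\Lambda$ be the closure of a nonempty bounded Lipschitz domain. Define
$$\Omega_N=\{\phi\ge0\text{ on }D_N\},\qquad P_N^+=P_N(\,\cdot\mid\Omega_N),\qquad m_N^+(x)=E_N^+\phi(x).$$
The entropic repulsion problem asks for the asymptotics of $P_N(\Omega_N)$ and of the field under $P_N^+$.

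### 1.2 Previous results

For quadratic $V$ the leading order is known. In $d\ge3$ it is due to Bolthausen, Deuschel and Zeitouni [BDZ] and Deuschel [De], and the pointwise height and local limit are due to Deuschel and Giacomin [DG1]. In $d=2$ it is due to Bolthausen, Deuschel and Giacomin [BDG]. Recent work treats the second-order term in $d=2$ [FLW], moving walls [LS], random conductances [CP] and other stationary fields [FFM]. All of these fields are Gaussian.

For general $V$, the best result I know of is that of Deuschel and Giacomin [DG2]. They bound the hard-wall probability and show that the height has order $\log N$ for $d=2$ and $\sqrt{\log N}$ for $d\ge3$. Their upper and lower constants do not match. This gap is noted in the surveys [Bo, §3] and [Ve, §3]. For the unconditioned planar field, Belius and Wu [BW] found the leading order of the maximum.

### 1.3 Results

Let $\dot H^1_0(\Lambda)$ be the completion of $C_c^\infty(\Lambda)$ in the Dirichlet norm, and let
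$$\operatorname{Cap}_\Lambda(D)=\min\Big\{\int|\nabla v|^2:\ v\in\dot H_0^1(\Lambda),\ v\ge1\text{ a.e. on }D\Big\}.$$
The unique minimizer $u$ is the equilibrium potential. It is continuous, equals $1$ on $D$, and satisfies $0<u\le1$ on $\Lambda$. The measure $-\Delta u$ is positive, is carried by $D$, and has mass $\operatorname{Cap}_\Lambda(D)$.

Let $\bar a>0$ be the homogenized stiffness, defined in (3.2) below. It is the constant in the central limit theorem of [NS, GOS], and the Hessian of the surface tension at zero tilt is $\bar a\,\mathrm{Id}$ [AW, AD]. We do not use these two identifications.

For $d\ge3$ define the *nonlinear capacity of a site*,
$$I(t)=\inf\{H(\psi):\ \psi\text{ finitely supported},\ \psi(0)=t\}.$$
This function is even, convex and comparable to $t^2$. Define $h_N>0$ by
$$h_N=\sqrt{\frac{2}{\pi\bar a}}\,\log N\quad(d=2),\qquad\qquad I(h_N)=2\log N\quad(d\ge3).$$

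**Theorem 1.** In both settings, the following hold for every compact $K\subset\Lambda$.

1. $\displaystyle\lim_{N\to\infty}\frac{\log P_N(\Omega_N)}{h_N^2N^{d-2}}=-\frac{\bar a}2\operatorname{Cap}_\Lambda(D)$.
2. $\displaystyle\lim_{N\to\infty}\max_{x\in K_N}E_N^+\Big[\big(\phi(x)/h_N-u(x/N)\big)^2\Big]=0$.
3. Let $x_N\in K_N$. Under $P_N^+$, the field $\nabla\phi(x_N+\cdot)$ converges in law to the zero-tilt gradient Gibbs state. If $d\ge3$, then $\phi(x_N+\cdot)-m_N^+(x_N)$ converges in law to $\mu$.
4. In setting (A), if one conditions on $\phi\ge0$ on all of $\Lambda_N$, then parts 2 and 3 hold with $u\equiv1$.

For $d\ge3$ let $G=(\nabla^*\nabla)^{-1}(0,0)$.

**Corollary 2.**

1. If $d=2$, then for every $V$,
$$\log P_N(\Omega_N)\sim-\frac1\pi\operatorname{Cap}_\Lambda(D)(\log N)^2 .$$
2. If $d\ge3$ and $V(t)\sim\kappa t^2/2$ as $t\to\infty$, then $h_N\sim\sqrt{4G\kappa^{-1}\log N}$ and
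$$\log P_N(\Omega_N)\sim-\frac{2\bar aG}{\kappa}\operatorname{Cap}_\Lambda(D)\,N^{d-2}\log N .$$
3. For $d\ge3$ there is a potential with $1\le V''\le2$ for which $\log P_N(\Omega_N)/(N^{d-2}\log N)$ has no limit.

### 1.4 Method

Our approach has a parallel in Sznitman's work on bulk deviations of random interlacements [Sz], whose terminology we borrow. He splits the field into a slowly varying *undertow* and local *wavelets*. A deviation of capacity order cannot spoil the wavelets in more than a vanishing fraction of suitably small boxes. A local constraint therefore becomes a constraint on the undertow, whose cost is a Dirichlet energy.

The ∇φ model has no exact decomposition of this kind. We obtain one by coupling the conditioned or tilted field with an equilibrium field. The equilibrium field supplies the wavelets, and the difference is the undertow.

Section 3 shows that the undertow costs $\bar a/2$ times its Dirichlet energy, far beyond the central limit regime. It uses the Langevin coupling of [FS], viewed as a homogenization problem as in [AD], and Tartar's method of oscillating test functions. Section 4 finds the height of the spikes of the wavelets. Section 5 combines the two. The use of tilting and FKG for the lower bound follows [BDZ].

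## 2. Tools

In setting (A) put $U=\Lambda_N$. In setting (B) it suffices to prove the theorem for $P_N=\mu_U$, where $U=B_{L_N}$ and $L_N/N\to\infty$ arbitrarily. Indeed, for fixed $N$ the set $\Omega_N$ is a $\mu$-continuity set of positive measure, and the marginals of $\mu_{B_L}$ have uniform Gaussian tails. A diagonal argument then gives the result for $\mu$.

From now on $P=\mu_U$, and we usually drop the index $N$. Put
$$S=h^2N^{d-2},\qquad\text{so that }S/\log N\to\infty .$$
Constants may depend on $d,V,\Lambda,D$ and on fixed compact sets and test functions. The norm $\|\cdot\|$ and the product $\langle\cdot,\cdot\rangle$ are those of $\ell^2$.

Let $G_U$ be the Dirichlet Green function of $\nabla^*\nabla$. Put $\|f\|_*^2=\langle f,G_Uf\rangle$ and $\sigma^2=\max_xG_U(x,x)$. Standard random walk estimates give $\sigma^2\le C$ if $d\ge3$, and
$$G_U(x,x)\le\tfrac1{2\pi}\log\operatorname{dist}(x,U^c)+C\qquad\text{if }d=2.\tag{2.1}$$
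In both cases $h^2/\sigma^2\ge c\log N$.

Let $\mu^f$ be the probability measure proportional to $e^{\langle f,\phi\rangle}\mu_U$, and let $m^f$ be its mean. By symmetry, $m^0=0$.

**(T1) Convexity** [BL, BoL]. Let $\nu\propto e^{-\mathcal H}$, where $\mathcal H-\frac{c_-}2\|\nabla\phi\|^2$ is convex and may take the value $+\infty$. If $F$ is $1$-Lipschitz for the norm $\|\nabla\phi\|$, then
$$E_\nu e^{t(F-E_\nu F)}\le e^{t^2/(2c_-)}\qquad(t\in\mathbb R).$$
Moreover, any $\nu'$ can be coupled with $\nu$ so that
$$\mathbb E\|\nabla\phi'-\nabla\phi\|^2\le(2/c_-)\operatorname{Ent}(\nu'|\nu).$$
This applies to $\nu=\mu^f$ and to $\nu=P^+$. The function $\langle g,\phi\rangle$ has Lipschitz constant $\|g\|_*$.

**(T2) FKG** [Fu]. Increasing functions are positively correlated under $\mu^f$, also after conditioning on positivity on a set of sites.

**(T3) Compactness** (discrete Rellich theorem). Suppose that $v_N$ vanishes off $U$ and $\|\nabla v_N\|^2\le CN^{d-2}$. Along a subsequence, $v_N(\lfloor N\cdot\rfloor)$ converges in $L^2_{\rm loc}$ to some $v\in\dot H_0^1(\Lambda)$, and
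$$N^{2-d}\langle\nabla [g(\cdot/N)],\nabla v_N\rangle\to\int\nabla g\cdot\nabla v\qquad\text{for all }g\in C_c^\infty(\Lambda).$$

**(T4) Nash–Aronson and De Giorgi–Nash–Moser estimates** ([GOS, Appendix B], [DD]; see also [AD]). Let $b(t,x)$ be diagonal matrices with entries in $[c_-,c_+]$, continuous in $t$. Let $p(s,y;t,x)$ be the kernel of $\partial_t+\nabla^*b\nabla$ with Dirichlet conditions off any set. Then $p\ge0$, $\sum_yp\le1$, and
$$p(s,y;t,x)\le C\tau^{-d/2}e^{-c|x-y|/\sqrt\tau},\qquad\tau=1\vee(t-s).\tag{2.2}$$
If $\partial_tv+\nabla^*b\nabla v=0$ in $(-L^2,0]\times B(x,L)$ and $L\ge4$, then
$$|\nabla v(0,x)|\le CL^{-\alpha}\Big(L^{-d-2}\int_{-L^2}^0\sum_{y\in B(x,L+1)}v(t,y)^2\,dt\Big)^{1/2}.\tag{2.3}$$
Here $C,c,\alpha>0$ depend only on $d$ and $c_\pm$.

We record two consequences for the kernel killed off $U$. First, there is a symmetric function $\bar G$, independent of $b$, such that for bounded $K$,
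$$\int_{-\infty}^tp(s,y;t,x)\,ds\le\bar G(x,y),\qquad\sup_x\sum_{y\in K_N}\bar G(x,y)\le CN^2.\tag{2.4}$$
For $d\ge3$ take $\bar G=C(1+|x-y|)^{2-d}$, which works for every $U$. For $d=2$, the Poincaré inequality on $U$ adds a factor $e^{-c\tau/N^2}$ to (2.2), and we integrate that bound.

Second, $p(s,\cdot\,;t,x)$ is the law of a killed random walk run backwards from $(t,x)$. So (2.2) on $\mathbb Z^d$ and the strong Markov property give
$$\sum_{y\in B(x,r)}p(s,y;t,x)\ge1-C\sqrt\tau/r\qquad\text{if }B(x,r)\subset U.\tag{2.5}$$

**Lemma 3 (smoothing).** Fix $v\in C(\Lambda)$, a compact $K\subset\Lambda$, and $M,\varepsilon>0$. There is a compact $K'\subset\Lambda$, and for each small $\tau>0$ there is $\delta>0$, such that the following holds for large $N$. If $|z|\le M$ on $U$ and $N^{-d}\sum_{y\in K'_N}|z(y)-v(y/N)|\le\delta$, then
$$\Big|\sum_yp(s,y;s+\tau N^2,x)z(y)-v(x/N)\Big|\le\varepsilon\qquad\text{for all }b,\ s\text{ and }x\in K_N.$$

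*Proof.* Choose $r$ so that the closed sup-norm $r$-neighbourhood $K'$ of $K$ lies in $\Lambda$, and so that $v$ oscillates by at most $\varepsilon/3$ on $r$-balls centred in $K$. By (2.5) and (2.2), the error is at most $\varepsilon/3+C\sqrt\tau/r+C\tau^{-d/2}\delta$. ∎

**(T5) Langevin coupling** [FS]. Take independent two-sided Brownian motions $(\beta_t(x))_{x\in\mathbb Z^d}$. On a finite set, with fixed boundary values, consider
$$d\phi_t=\big(f-\nabla^*V'(\nabla\phi_t)\big)dt+\sqrt2\,d\beta_t .$$
The drift is Lipschitz and strictly dissipative. Solutions started at time $-T$ therefore converge, as $T\to\infty$, to a stationary solution that is a function of the Brownian increments. Its law at a fixed time is the corresponding Gibbs measure, which is reversible.

The difference $w=\phi'-\phi$ of two solutions driven by the same noise satisfies, on their common domain,
$$\partial_tw+\nabla^*b\nabla w=f'-f,\qquad b_i=\int_0^1V''(\nabla_i\phi+s\nabla_iw)\,ds.\tag{2.6}$$
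In particular, consider two stationary solutions with the same domain and the same $f$. By the maximum principle, their difference lies between the minimum and the maximum of the difference of their boundary values.

Write $\phi^f$ for the stationary solution on $U$ with zero boundary values, and $\phi=\phi^0$. For $w=\phi^f-\phi$ we have $\mathbb Ew=m^f$ and
$$w(t,x)=\int_{-\infty}^t\sum_yp(s,y;t,x)f(y)\,ds,\qquad\mathbb E\|\nabla w\|^2\le c_-^{-2}\|f\|_*^2.\tag{2.7}$$
The inequality follows from $\mathbb E\langle\nabla w,b\nabla w\rangle=\mathbb E\langle f,w\rangle$, which holds by stationarity.

Similarly, $0\le\phi^{f+s\delta_x}-\phi^f\le s\bar G(\cdot,x)$ for $s\ge0$. Let $F$ be bounded, increasing and $C^1$, with bounded derivatives $\partial_yF=\partial F/\partial\phi(y)$. Differentiating $\mathbb EF(\phi^{f+s\delta_x})$ at $s=0$ gives
$$\operatorname{Cov}_{\mu^f}(\phi(x),F)\le\sum_y\bar G(x,y)\,E_{\mu^f}[\partial_yF].\tag{2.8}$$

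## 3. The cost of the undertow

### 3.1 The stationary environment and its correctors

Space-time shifts preserve the law of the Brownian increments, and the spatial shifts alone are ergodic. For a random variable $F$, write $F(x)$ for its spatial shift by $x$. Fields without a time argument are evaluated at time $0$.

Let $\phi_A$ be the stationary solution on a finite set $A$ with zero boundary values and $f=0$. If $A$ and $A'$ both contain $B(x,L)$, then (2.6), (2.3) and (T1) give
$$\mathbb E|\nabla\phi_A(x)-\nabla\phi_{A'}(x)|^2\le CL^{-2\alpha}\max_y\big(G_A(y,y)+G_{A'}(y,y)\big).$$
Summing over dyadic scales, we see that $\nabla\phi_{B_L}(x)$ converges in $L^2$ to a stationary field $\eta(x)$. Its law is the zero-tilt gradient state and has the symmetries of the lattice.

Call $x$ *deep* if $\operatorname{dist}(x,U^c)\ge n:=e^{\sqrt{\log N}}$. The same estimate gives, uniformly over $x$ within distance $1$ of a deep site,
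$$\mathbb E|\nabla\phi(x)-\eta(x)|^2\le Cn^{-2\alpha}\log N\to0.\tag{3.1}$$

Put $a=\operatorname{diag}(V''(\eta_i))$. On $L^2(\mathbb P)$, let $\nabla_jF=F(e_j)-F$, and let $\partial$ be the skew-adjoint generator of the time shifts. In the joint spectral representation these operators act as $e^{ik_j}-1$ and $i\omega$. By spatial ergodicity, the projection on $\{k=0\}$ is the expectation.

The operator
$$T=c_+\nabla(c_+\nabla^*\nabla-\partial)^{-1}\nabla^*,$$
defined to be zero on $\{k=0\}$, has norm at most $1$. Hence for $\xi\in\mathbb R^d$ the contraction principle gives a unique $\Psi\in L^2(\mathbb P)^d$ with
$$\Psi=T[(1-a/c_+)(\xi+\Psi)].$$
It has mean zero. Put $q=a(\xi+\Psi)$. The linear map $\xi\mapsto\mathbb Eq$ commutes with signed permutations of the coordinates, so it is scalar. We define $\bar a$ by
$$\mathbb Eq=\bar a\,\xi.\tag{3.2}$$

Let $\Pi$ be the spectral projection on $\{\nabla^*\nabla\ge\delta\}$. Then $\Pi F\to F-\mathbb EF$ in $L^2$ as $\delta\downarrow0$. Define
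$$\chi=(c_+\nabla^*\nabla-\partial)^{-1}\nabla^*\Pi[(c_+-a)(\xi+\Psi)],$$
$$J=\nabla(\nabla^*\nabla)^{-1}\chi,\qquad\Sigma_{ij}=(\nabla^*\nabla)^{-1}\Pi(\nabla_jq_i-\nabla_iq_j).$$
These variables are centred and square integrable. The matrix $\Sigma$ is antisymmetric, and $\chi$ and $J$ lie in the domain of $\partial$. The definitions give, in turn,
$$\nabla\chi=\Pi\Psi,\qquad\partial\chi=\nabla^*\Pi q,\qquad\nabla^*J=\chi,\qquad\Pi q_i=\partial J_i+\sum_j\nabla_j^*\Sigma_{ij}.\tag{3.3}$$

In particular $\mathbb E[\Pi\Psi\cdot q]=\mathbb E[\chi\,\partial\chi]=0$. Letting $\delta\downarrow0$, we get
$$\bar a|\xi|^2=\mathbb E[(\xi+\Psi)\cdot a(\xi+\Psi)]\ge c_-|\xi|^2 .$$

### 3.2 Uniform linear response

Put $\operatorname{err}(g)=\|\nabla\nabla g\|^2+\|\nabla g\|_4^4$. The next estimate places no restriction on the size or the regularity of the tilt $f$.

**Proposition 4.** For every $\varepsilon>0$ there are $C_\varepsilon$ and $N_\varepsilon$ such that, for $N\ge N_\varepsilon$, every $f:U\to\mathbb R$ and every $g$ supported on deep sites,
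$$\big|\langle g,f\rangle-\bar a\langle\nabla g,\nabla m^f\rangle\big|\le\varepsilon\big(\|\nabla g\|^2+\|f\|_*^2\big)+C_\varepsilon\operatorname{err}(g).$$

*Proof.* Let $w=\phi^f-\phi$, let $b$ be as in (2.6), and put $W=(\mathbb E\|\nabla w\|^2)^{1/2}\le C\|f\|_*$. By (2.7), $w$ and its time derivative are bounded. So $w(x)$ lies in the domain of $\partial$, with $\partial w=f-\nabla^*b\nabla w$ on $U$. Taking expectations,
$$\langle g,f\rangle-\bar a\langle\nabla g,\nabla m^f\rangle=\mathbb E\langle\nabla g,(b-\bar a)\nabla w\rangle.$$
It therefore suffices to bound $\mathbb E\langle\theta\nabla w,(b-\bar a)\xi\rangle$ for $\xi=e_l$ and $\theta=\nabla_lg$.

Choose $\delta$ so that $\Psi-\Pi\Psi$ and $q-\bar a\xi-\Pi q$ have $L^2$ norm at most $\varepsilon$. At each site,
$$(b-\bar a)\xi=(\Pi q-b\nabla\chi)+r,$$
where
$$r=(b-a)(\xi+\Psi)+(q-\bar a\xi-\Pi q)+b(\Pi\Psi-\Psi).$$

*The main term.* We insert the last identity of (3.3). Summation by parts gives
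$$\sum_{i,j}\langle\theta\nabla_iw,\nabla_j^*\Sigma_{ij}\rangle=\sum_{i,j}\langle\theta\nabla_j\nabla_iw,\Sigma_{ij}\rangle+\sum_{i,j}\langle(\nabla_j\theta)\nabla_iw(\cdot+e_j),\Sigma_{ij}\rangle.$$
The first sum vanishes by antisymmetry. The second has expectation at most $C_\varepsilon\|\nabla\theta\|W$ in absolute value.

Next, $\partial$ is skew-adjoint and $\nabla^*(\theta J)$ is supported in $U$. Since $f$ is deterministic and $\mathbb EJ=0$,
$$\mathbb E\langle\theta\nabla w,\partial J\rangle=-\mathbb E\langle\partial w,\nabla^*(\theta J)\rangle=\mathbb E\langle b\nabla w,\nabla\nabla^*(\theta J)\rangle.$$
Because $\nabla^*J=\chi$, each component of $\nabla\nabla^*(\theta J)(x)-\theta(x)\nabla\chi(x)$ is a sum of boundedly many terms $\pm(\theta(y)-\theta(x))J_i(y)$ with $|y-x|_1\le2$. Hence
$$\big|\mathbb E\langle\theta\nabla w,\Pi q-b\nabla\chi\rangle\big|\le C_\varepsilon\|\nabla\theta\|\,W.\tag{3.4}$$

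*The remainder.* Choose $M$ with $\mathbb E[|\xi+\Psi|^2;\ |\eta|+|\Psi|>M]\le\varepsilon^2$. The function $V''$ is uniformly continuous on compact sets. So on $\{|\eta|+|\Psi|\le M\}$ we have $|(b-a)(\xi+\Psi)|\le\varepsilon$, unless $|\nabla\phi-\eta|+|\nabla w|$ exceeds some $\delta'(\varepsilon)>0$. Markov's inequality and (3.1) give, for large $N$ and $x\in\operatorname{supp}\theta$,
$$\mathbb E|r(x)|^2\le C\varepsilon^2+C_\varepsilon\,\mathbb E|\nabla w(x)|.$$
Two applications of Cauchy–Schwarz now give
$$|\mathbb E\langle\theta\nabla w,r\rangle|\le W\big(C\varepsilon^2\|\theta\|^2+C_\varepsilon\|\theta\|_4^2W\big)^{1/2}.\tag{3.5}$$

By Young's inequality, the sum of (3.4) and (3.5) is at most
$$C\varepsilon(\|\theta\|^2+W^2)+C_\varepsilon(\|\nabla\theta\|^2+\|\theta\|_4^4).$$
Sum over $l$ and rename $\varepsilon$. ∎

**Corollary 5.** For every $\varepsilon>0$, all large $N$, and all $\psi$ supported on deep sites,
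$$\Big|\log Ee^{\langle\nabla\psi,\nabla\phi\rangle}-\frac{\|\nabla\psi\|^2}{2\bar a}\Big|\le\varepsilon\|\nabla\psi\|^2+C_\varepsilon\operatorname{err}(\psi).$$

*Proof.* Let $f=\nabla^*\nabla\psi$, so that $\|f\|_*=\|\nabla\psi\|$. The logarithm equals $\int_0^1\langle\nabla\psi,\nabla m^{sf}\rangle\,ds$. Apply Proposition 4 to $sf$ and $g=\psi$. ∎

For $g\in C_c^\infty(\Lambda)$, the function $g_N=h\,g(\cdot/N)$ is supported on deep sites for large $N$, and
$$\|\nabla g_N\|^2/S\to\int|\nabla g|^2,\qquad\operatorname{err}(g_N)=O(h^4N^{d-4})=o(S).\tag{3.6}$$

**Lemma 6 (tilted fields).** Let $\rho\in C_c^\infty(\Lambda)$, and let $v\in\dot H_0^1(\Lambda)$ solve $-\Delta v=\rho$. Put $f=\bar ahN^{-2}\rho(\cdot/N)$ and $w=\phi^f-\phi$. Then $\|f\|_*^2\le CS$ and $|w|\le Ch$. For compact $K\subset\Lambda$, $\varepsilon>0$ and large $N$,
$$\mathbb P\Big(\max_{x\in K_N}|w(x)/h-v(x/N)|>\varepsilon\Big)\le e^{-c_\varepsilon S}.\tag{3.7}$$
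Moreover, $m^f/h-v(\cdot/N)\to0$ uniformly on $K_N$, and
$$\frac{\langle f,m^f\rangle}S\to\bar a\int\rho v,\qquad\frac{\log Ee^{\langle f,\phi\rangle}}S\to\frac{\bar a}2\int\rho v.\tag{3.8}$$

*Proof.* The first two bounds follow from (2.4) and (2.7). Also $\|\nabla m^f\|^2\le CS$, so (T3) applies to $m^f/h$. By Proposition 4 and (3.6), any limit point $\tilde v$ satisfies $\int\nabla g\cdot\nabla\tilde v=\int g\rho$ for all $g\in C_c^\infty(\Lambda)$. Thus $m^f(\lfloor N\cdot\rfloor)/h\to v$ in $L^2_{\rm loc}$.

Let $K'\subset\Lambda$ be compact. For $\zeta$ vanishing off $U$,
$$N^{-d}\sum_{K'_N}|\zeta|\le N^{-d}\|1_{K'_N}\|_*\,\|\nabla\zeta\|\le CN^{1-d/2}\|\nabla\zeta\|.$$
So the variables $N^{-d}\sum_{K'_N}|\phi^f-m^f|$ and $N^{-d}\sum_{K'_N}|\phi|$ are $CN^{1-d/2}$-Lipschitz. Their means are $O(\sigma)=o(h)$. Since $w-m^f=(\phi^f-m^f)-\phi$, (T1) shows that, at any fixed time,
$$N^{-d}\sum_{y\in K'_N}|w(y)/h-v(y/N)|\le\delta$$
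with probability at least $1-e^{-c_\delta S}$.

By Duhamel's formula,
$$w(0,x)=\sum_yp(-\tau N^2,y;0,x)\,w(-\tau N^2,y)+O(\tau h).$$
Lemma 3 with small $\tau$ now gives (3.7). Together with $|w|\le Ch$, this gives the uniform convergence of $m^f/h$ and the first limit in (3.8). The second limit follows from $\log Ee^{\langle f,\phi\rangle}=\int_0^1\langle f,m^{sf}\rangle\,ds$ by dominated convergence. ∎

## 4. The spikes of the wavelets

Let $\Gamma_\ell=\log\ell$ if $d=2$, and $\Gamma_\ell=1$ if $d\ge3$.

**Proposition 7.** Let $\varepsilon\in(0,1)$.

**(a)** There is $\delta>0$ such that, for large $N$ and all $x\in U$,
$$P(\phi(x)\ge(1+\varepsilon)h)\le N^{-2-\delta}.$$

**(b)** There are integers $\ell=\ell_N\to\infty$ with $\ell^d\Gamma_\ell=o(N^2)$ such that, for large $N$, every cube $B\subset D_N$ of side $\ell$ satisfies $E\max_B\phi\ge(1-\varepsilon)h$.

### 4.1 Proof for $d\ge3$

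Write $\phi_e$ for the gradient of $\phi$ on an edge $e$. Suppose that $\psi$ vanishes off a finite set, and that on this set it solves $\nabla^*V'(\nabla\psi)=\lambda\delta_x$ with $\lambda\ge0$. This is a linear equation with coefficients $\int_0^1V''(s\psi_e)\,ds\in[c_-,c_+]$. Hence, by (2.4),
$$0\le\psi(y)\le C\lambda(1+|y-x|)^{2-d}.\tag{4.1}$$

**Step 1: the upper tail.** We show that, for $t\ge1$ and all $x\in U$,
$$P(\phi(x)\ge t)\le\exp\big(-I(t)+Ct^{3/2}\big).\tag{4.2}$$

Let $\lambda$ be a subgradient of $I$ at $t$, so that $ct\le\lambda\le Ct$. Let $\psi$ maximize $\lambda\psi(x)-H(\psi)$ among functions vanishing off $U$. It solves the equation above, and
$$\lambda\psi(x)-H(\psi)\le\lambda\psi(x)-I(\psi(x))\le\lambda t-I(t).$$

Let $\mathcal E$ be the set of edges with an endpoint at which $\psi>\sqrt\lambda$. Using (4.1), and then testing the equation with $\psi\wedge\sqrt\lambda$, we get
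$$|\mathcal E|\le C\lambda^{d/(2d-4)}\le Ct^{3/2},\qquad c_-\sum_{e\notin\mathcal E}\psi_e^2\le\lambda^{3/2}.\tag{4.3}$$

Let $Z$ be the partition function of $P$. Shift the field by $\psi$ and use $\lambda\phi(x)=\sum_eV'(\psi_e)\phi_e$. This gives
$$Ee^{\lambda\phi(x)}=\frac{e^{\lambda\psi(x)}}Z\int\exp\Big(-\sum_e\big[V(\phi_e+\psi_e)-V'(\psi_e)\phi_e\big]\Big)d\phi.$$
For $e\in\mathcal E$, bound the square bracket below by $V(\psi_e)+c_-\phi_e^2/2$. For $e\notin\mathcal E$, bound it below by $V(\phi_e)+\psi_eV'(\phi_e)-V'(\psi_e)\phi_e$.

Let $E'$ and $Z'$ refer to the model in which $V(s)$ is replaced by $c_-s^2/2$ on $\mathcal E$. By (4.3),
$$Ee^{\lambda\phi(x)}\le e^{\lambda t-I(t)+Ct^{3/2}}\,\frac{Z'}Z\,E'e^Y,\qquad Y=\sum_{e\notin\mathcal E}\big(V'(\psi_e)\phi_e-\psi_eV'(\phi_e)\big).$$

The modified model is symmetric and satisfies (T1). The function $Y$ is odd and, by (4.3), $Ct^{3/4}$-Lipschitz. So $E'e^Y\le e^{Ct^{3/2}}$. Also $E'\phi_e^2\le1/c_-$, so Jensen's inequality gives $Z/Z'\ge e^{-C|\mathcal E|}$. Chebyshev's inequality proves (4.2).

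By convexity, $I((1+\varepsilon)h)\ge2(1+\varepsilon)\log N$. Since $h^{3/2}=o(\log N)$, part (a) follows.

**Step 2: localization of $I$.** Define $I_L$ like $I$, but with $\psi$ supported in $B_L$. We claim that for every $\varepsilon\in(0,1)$ and all $L\ge L(\varepsilon)$,
$$I_L((1-\varepsilon)t)\le I(t)\le I_L(t)\qquad\text{for all }t>0.\tag{4.4}$$

The second inequality is trivial. For the first, take any finite set containing $0$, and let $\psi$ minimize $H$ among functions supported there with $\psi(0)=t$. It solves $\nabla^*V'(\nabla\psi)=\lambda\delta_0$ on that set, where
$$0\le\lambda t=\langle\nabla\psi,V'(\nabla\psi)\rangle\le CH(\psi)\le CH(t\delta_0)\le Ct^2.$$
By (4.1), $(\psi-\varepsilon t)_+$ is supported in $B_L$ once $L\ge L(\varepsilon)$. Its energy is at most $H(\psi)$, which proves (4.4).

**Step 3: producing spikes.** Let $\psi$ attain $I_L(t)$. Then $\|\nabla\psi\|\le Ct$ and
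$$H(\phi+\psi)\le H(\phi)+H(\psi)+c_+\|\nabla\psi\|\,\|\nabla\phi\|.$$
Shift by $\psi$ and apply Jensen's inequality conditionally on $\phi(0)\ge0$. This gives
$$\mu_{B_L}(\phi(0)\ge t)\ge\tfrac12\exp(-I_L(t)-C_Lt).$$
Take $L=L(\varepsilon/2)$ and $t=(1-\varepsilon/2)^2h$. By (4.4) and convexity, $I_L(t)\le(2-\varepsilon)\log N$. So this probability is at least $N^{-2+\varepsilon-o(1)}$.

Let $\ell=\lfloor N^{(2-\varepsilon/2)/d}\rfloor$. A cube $B\subset D_N$ of side $\ell$ contains at least $c_LN^{2-\varepsilon/2}$ disjoint translates of $B_{L+1}$. Condition on the field outside the corresponding translates of $B_L$. By (T1) and Markov's inequality, with probability $1-o(1)$ at least half of these boxes have all their boundary values above $-\sqrt h$.

The boxes are conditionally independent. By the comparison in (T5), in each such box the centre exceeds $t-\sqrt h$ with conditional probability at least $N^{-2+\varepsilon-o(1)}$. Hence $P(\max_B\phi\ge t-\sqrt h)\to1$, uniformly in $B$. Finally, $E(\max_B\phi)_-\le C$ and $t=(1-\varepsilon+\varepsilon^2/4)h$. This proves (b). ∎

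### 4.2 Proof for $d=2$

Here the proposition is a variant of results of Belius and Wu [BW]. We derive the form we need from Corollary 5, using the rooted-measure argument of multiplicative chaos, which goes back to [KP].

For $2n\le R\le\frac12\operatorname{dist}(x,U^c)$ and $1\le r\le R/2$, put
$$\psi_{x,r}(y)=\frac1{2\pi}\log_+\frac R{|y-x|\vee r}.$$
Then $\psi_{x,r}$ is supported on deep sites and $\operatorname{err}(\psi_{x,r})\le C$. For a common $R$ and $|x-y|\le R/2$,
$$\langle\nabla\psi_{x,r},\nabla\psi_{y,r'}\rangle=\frac1{2\pi}\log\frac R{|x-y|\vee r\vee r'}+O(\sqrt{\log N}).\tag{4.5}$$
To see this, note that in the continuum $-\Delta\psi_{x,r}$ is the difference of the uniform probability measures on the circles of radii $r$ and $R$ about $x$. This gives the continuum formula with error $O(1)$. The discrete gradient, extended to be constant on unit cells, differs from the continuum gradient by $O(1)$ in $L^2$, and both have norm $O(\sqrt{\log N})$.

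Put $\lambda=\sqrt{8\pi\bar a}$, so that $\lambda h=4\log N$. Define $Y_{x,r}=\lambda\langle\nabla\psi_{x,r},\nabla\phi\rangle$ and $Y_x=Y_{x,1}$. By Corollary 5 and (4.5), uniformly over sums of at most three terms with bounded coefficients,
$$\log E\exp\sum_js_jY_{x_j,r_j}=2\sum_{j,k}s_js_k\log\frac R{|x_j-x_k|\vee r_j\vee r_k}+o(\log N).\tag{4.6}$$

If $R\ge c\operatorname{dist}(x,U^c)$, then (2.1) and (4.5) give
$$\|\delta_x-\nabla^*\nabla\psi_{x,1}\|_*^2=G_U(x,x)-2\psi_{x,1}(x)+\|\nabla\psi_{x,1}\|^2=O(\sqrt{\log N}).$$
By (T1), it follows that
$$P(|\lambda\phi(x)-Y_x|>s)\le2\exp\big(-cs^2/\sqrt{\log N}\big).\tag{4.7}$$

**Proof of (a).** If $\operatorname{dist}(x,U^c)<4n$, then $G_U(x,x)=O(\sqrt{\log N})$ and (T1) suffices. Otherwise take $R=\frac12\operatorname{dist}(x,U^c)$. By (4.6), $Ee^{Y_x}\le N^{2+o(1)}$. Thus
$$P\big(Y_x\ge(4+2\varepsilon)\log N\big)\le N^{-2-2\varepsilon+o(1)},$$
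and (4.7) completes the proof.

**Proof of (b).** Take $\ell=\lfloor N/\log N\rfloor$ and $R=\frac N2\operatorname{dist}(D,\Lambda^c)$, and fix $\delta\in(0,1)$. For $x\in B$, let $Q_x$ be the probability measure proportional to $e^{Y_x}P$. Let $r$ range over the powers of $2$ in $[1,4\ell]$, and put
$$A_r=\{y\in B:\ r/2<|y-x|\vee1\le r\}.$$
By (4.6), for $|s|\le1$ and $y\in A_r$,
$$\log E_{Q_x}e^{sY_{x,r}}=(4s+2s^2)\log(N/r)+o(\log N),\qquad E_{Q_x}e^{Y_y-Y_{x,r}}=r^2N^{o(1)}.$$
Apply Chebyshev's inequality with $s=\pm\delta/4$, Markov's inequality, and a union bound over $r$. With $Q_x$-probability $1-o(1)$, for all $r$,
$$|Y_{x,r}-4\log(N/r)|\le\delta\log N,\qquad\sum_{y\in A_r}e^{Y_y-Y_{x,r}}\le r^4N^\delta.$$
On this event $\max_BY\ge(4-\delta)\log N$ and $\sum_{y\in B}e^{Y_y}\le N^{4+2\delta+o(1)}$.

The mixture $Q=|B|^{-1}\sum_{x\in B}Q_x$ has density $N^{-4+o(1)}\sum_{y\in B}e^{Y_y}$ with respect to $P$. So, with $Q$-probability at least $1/2$, this density is at most $N^{3\delta}$ and $\max_BY\ge(4-\delta)\log N$. Consequently
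$$P\big(\max_BY\ge(4-\delta)\log N\big)\ge\tfrac12N^{-3\delta}.$$

The function $\max_BY$ is $C\sqrt{\log N}$-Lipschitz. So (T1) forces
$$E\max_BY\ge(4-\delta-C\sqrt\delta)\log N .$$
By (4.7), $E\max_B|\lambda\phi-Y|=O((\log N)^{3/4})$. Taking $\delta$ small proves (b). ∎

## 5. Proof of Theorem 1

### 5.1 Lower bound on the probability

Fix $\varepsilon\in(0,1)$. Mollify the measure $-\Delta u$ with a radial kernel and multiply it by $1+5\varepsilon$. This gives $0\le\rho\in C_c^\infty(\Lambda)$. Since $u$ is continuous, the potential $v$ of $\rho$ tends uniformly to $(1+5\varepsilon)u$ as the mollification radius tends to zero. We may therefore assume that
$$v\ge1+4\varepsilon\text{ on }D,\qquad v\le u+6\varepsilon\text{ on }\Lambda,\qquad\int\rho v\le(1+C\varepsilon)\operatorname{Cap}_\Lambda(D).$$

Take $f$ as in Lemma 6 and put $\nu=\mu^f$. Write $\phi^f=\phi+w$. By (3.7), Proposition 7(a) and symmetry, there is $\delta>0$ such that, for large $N$,
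$$\nu(\phi(x)\le1)\le N^{-2-\delta}\qquad\text{for all }x\in D_N.\tag{5.1}$$
By FKG, $\nu(\Omega_N)\ge\exp(-CN^{d-2-\delta})=e^{-o(S)}$. By (T1),
$$\nu\big(\langle f,\phi-m^f\rangle>\varepsilon S\big)\le e^{-c_\varepsilon S}.$$
Therefore
$$P(\Omega_N)=Ee^{\langle f,\phi\rangle}\,E_\nu\big[e^{-\langle f,\phi\rangle};\Omega_N\big]\ge Ee^{\langle f,\phi\rangle}\,e^{-\langle f,m^f\rangle-\varepsilon S-o(S)}.$$
Use (3.8) and let $\varepsilon\downarrow0$ to get
$$\limsup_{N\to\infty}\frac{-\log P(\Omega_N)}S\le\frac{\bar a}2\operatorname{Cap}_\Lambda(D).\tag{5.2}$$

### 5.2 The wall constrains the undertow

By (5.2), $\operatorname{Ent}(P^+|P)=-\log P(\Omega_N)\le CS$. So (T1) gives a coupling of $\phi^+\sim P^+$ and $\phi\sim P$ in which $z=\phi^+-\phi$ satisfies
$$\mathbb Ez=m^+,\qquad\|\nabla m^+\|^2\le\mathbb E\|\nabla z\|^2\le CS.$$
Given any subsequence, use (T3) to extract a further one along which $m^+/h$ has a limit $\tilde u\in\dot H_0^1(\Lambda)$.

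Fix $\varepsilon$ and take $\ell$ from Proposition 7(b). Tile $\mathbb Z^d$ by cubes of side $\ell$ and keep those contained in $D_N$. They cover all but $o(N^d)$ sites of $D_N$. On each such cube $B$ we have $z\ge-\phi$, and hence
$$\min_Bm^+\ge\mathbb E\max_B(-\phi)-\mathbb E\operatorname{osc}_Bz\ge(1-\varepsilon)h-\mathbb E\operatorname{osc}_Bz.$$
The effective resistance within $B$ between any two of its points is at most $C\Gamma_\ell$. Equivalently,
$$(\operatorname{osc}_Bz)^2\le C\Gamma_\ell\sum_{e\subset B}z_e^2 .$$
Summing over the cubes gives
$$\sum_B\sum_{x\in B}\big((1-\varepsilon)h-m^+(x)\big)_+^2\le C\ell^d\Gamma_\ell S=o(h^2N^d).$$
This is the analogue of the fact, in [Sz], that most boxes are good. Since $\varepsilon$ is arbitrary, $\tilde u\ge1$ a.e. on $D$.

For $g\in C_c^\infty(\Lambda)$ put $\psi=\bar ah\,g(\cdot/N)$. The entropy inequality, Corollary 5 and (3.6) give, along the subsequence,
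$$\frac{-\log P(\Omega_N)}S\ge\frac{\langle\nabla\psi,\nabla m^+\rangle-\log Ee^{\langle\nabla\psi,\nabla\phi\rangle}}S\longrightarrow\bar a\int\Big(\nabla g\cdot\nabla\tilde u-\tfrac12|\nabla g|^2\Big).$$
The supremum of the limit over $g$ is $\frac{\bar a}2\int|\nabla\tilde u|^2$, which is at least $\frac{\bar a}2\operatorname{Cap}_\Lambda(D)$. Together with (5.2), this proves **part 1**. It also forces $\tilde u=u$, so
$$m^+(\lfloor N\cdot\rfloor)/h\to u\quad\text{in }L^2_{\rm loc}.\tag{5.3}$$

### 5.3 Pointwise upper bound on the height

Let $f\ge0$ and $\nu$ be as in §5.1. Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $F=\prod_{y\in D_N}\vartheta(\phi(y))$.

The measure $F\nu/E_\nu F$ has an increasing density with respect to $P^+$. So FKG and (2.8) give
$$m^+(x)\le\frac{E_\nu[\phi(x)F]}{E_\nu F}\le E_\nu\phi(x)+\sum_{y\in D_N}\bar G(x,y)\frac{E_\nu\partial_yF}{E_\nu F}.$$
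Let $F_y$ be the product $F$ with the factor at $y$ omitted. By FKG,
$$E_\nu\partial_yF\le C\,\nu(\phi(y)\le1)\,E_\nu F_y,\qquad E_\nu F\ge\nu(\phi(y)\ge1)\,E_\nu F_y.$$
With (5.1) and (2.4), we obtain
$$m^+(x)\le E_\nu\phi(x)+CN^{-\delta}\qquad\text{for all }x\in U.\tag{5.4}$$

FKG also gives $m^+\ge0$. By Lemma 6, it follows that $0\le m^+\le Ch$ on $U$. Since $v\le u+6\varepsilon$ and $\varepsilon$ is arbitrary, it also follows that $m^+(x)/h\le u(x/N)+o(1)$ uniformly on $K_N$.

### 5.4 Pointwise lower bound on the height

Fix $x\in K_N$. Let $\Phi_t(\zeta)$ be the expected height at $x$ at time $t$ for the dynamics with $f=0$ started from $\zeta$. By (2.6), $\Phi_t$ is increasing and Lipschitz. For smooth, bounded, increasing $F$ with bounded derivatives, reversibility gives
$$\frac d{dt}E[F\Phi_t]=-E\sum_y\partial_yF\,\partial_y\Phi_t\le0.$$
Take $F=\prod_{y\in D_N}\vartheta(k\phi(y))$ and let $k\to\infty$. We get $m^+(x)\ge E^+\Phi_t$ for all $t\ge0$.

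Now start two copies of the dynamics from independent $\phi^+\sim P^+$ and $\phi\sim P$, and drive them by the same noise. Since $E\Phi_t=0$, (2.6) gives
$$m^+(x)\ge\mathbb E\sum_yp(0,y;t,x)\big(\phi^+(y)-\phi(y)\big)\ge\mathbb E\sum_yp(0,y;t,x)\,m^+(y)-C\sigma.$$
The last step uses the deterministic bound (2.2), together with $\mathbb E|\phi^+(y)-m^+(y)-\phi(y)|\le C\sigma$ from (T1).

Take $t=\tau N^2$ and apply Lemma 3 to $z=m^+/h$, using (5.3). This gives $m^+(x)/h\ge u(x/N)-o(1)$ uniformly on $K_N$. Since $\operatorname{Var}_{P^+}\phi(x)\le C\sigma^2=o(h^2)$, **part 2** follows.

### 5.5 The local limit

Let $L=\lceil(\log N)^{2/\alpha}\rceil$ and $B=B(x_N,L)$. Recall that $u>0$ and $h^2/\sigma^2\ge c\log N$. By part 2 and (T1), with $P^+$-probability $1-o(1)$ the values of $\phi$ on the outer boundary of $B$ lie in $[ch,2h]$. Fix such boundary values.

Couple the unconditioned Gibbs measure having these boundary values with $\phi_B$, as in (T5). The difference $w$ lies in $[ch,2h]$ at all times. By (T1) and a union bound, $\phi_B+w\ge0$ on $B$ with probability $1-o(1)$. So the wall changes the law in $B$ by $o(1)$ in total variation.

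By (2.3), $|\nabla w|\le ChL^{-\alpha}\to0$ on $B(x_N,L/4)$. Since $\nabla\phi_B(x_N+\cdot)$ converges in law to $\eta$, so does $\nabla\phi(x_N+\cdot)$ under $P^+$.

Now let $d\ge3$. Under $P^+$ the gradients have bounded variances by (T1), and they converge in law. So their means converge to $\mathbb E\eta=0$. Let $M_k$ denote the average over $B(x_N,k)$, and write
$$\phi(x_N+y)-m^+(x_N)=[\phi(x_N+y)-M_k\phi]+M_k(\phi-m^+)+[M_km^+-m^+(x_N)].$$
For fixed $k$, the first term depends only on gradients. It converges in law, jointly in $y$, to its counterpart under $\mu$. The third term tends to $0$. The second term is centred and has variance at most $Ck^{2-d}$ by (T1), and the same is true of the block average under $\mu$. Letting $k\to\infty$ proves **part 3**.

### 5.6 The wall on the whole domain

In setting (A), condition on $\phi\ge0$ on all of $U$. By FKG, enlarging the wall increases $m^+$. Every compact $K\subset\Lambda$ lies in an admissible $D$. So part 2 gives $m^+\ge(1-o(1))h$ on $K_N$.

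For the upper bound, put $s=(1+2\varepsilon)h$, and let $\nu$ be the law of $\phi+s1_U$ under $P$. Its density with respect to $P$ is
$$\exp\sum_{x\in U,\ y\notin U,\ x\sim y}\big[V(\phi(x))-V(\phi(x)-s)\big],$$
which is increasing because $V$ is convex. As a translate of $P$, the measure $\nu$ satisfies FKG and (2.8). By Proposition 7(a), it satisfies (5.1) at every site of $U$.

The proof of (5.4), with $U$ in place of $D_N$, now gives $m^+\le(1+2\varepsilon)h+o(1)$. This proves part 2 with $u\equiv1$, and §5.5 applies unchanged. This proves **part 4**. ∎

## 6. Proof of Corollary 2

Part 1 follows by inserting the value of $h_N$ in Theorem 1. The factor $\bar a$ cancels.

Let $d\ge3$. Suppose that $t_k\to\infty$ and $V(t_ks)/t_k^2\to\kappa s^2/2$ for every $s$. These functions are convex and uniformly coercive, so the convergence is locally uniform and the finite-dimensional minima converge:
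$$I_L(st_k)/t_k^2\to\frac{\kappa s^2}{2G_{B_L}(0,0)}.$$
By (4.4), letting $L\to\infty$ and then $\varepsilon\downarrow0$,
$$I(t_k)/t_k^2\to\frac{\kappa}{2G}.\tag{6.1}$$
Under the assumption of part 2, this holds along every sequence $t_k\to\infty$. So $h_N^2\sim4G\kappa^{-1}\log N$, and part 2 follows from Theorem 1.

For part 3, let $r_k=(k+2)!$. Choose an even continuous $V''$ with values in $[1,2]$ that equals $1$ on $[r_k+1,r_{k+1}]$ for even $k$, and equals $2$ there for odd $k$. Put $t_k=\sqrt{r_kr_{k+1}}$. Then (6.1) holds with $\kappa=1$ along even $k$ and with $\kappa=2$ along odd $k$.

For $N_k=\lceil e^{I(t_k)/2}\rceil$, convexity of $I$ gives $h_{N_k}\sim t_k$. By Theorem 1, the sequence $\log P_N(\Omega_N)/(N^{d-2}\log N)$ has both $-2\bar aG\operatorname{Cap}_\Lambda(D)$ and $-\bar aG\operatorname{Cap}_\Lambda(D)$ as limit points. ∎
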